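\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\J{\mathcal{J}}
\def\L{\mathcal{L}}
\def\D{\mathcal{D}}
\def\sd{\mathsf{d}}
\def\e{\epsilon}
\newcommand{\inner}[2]{\left\langle#1,#2\right\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\title{Flying wings in the wild}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Epicureans believed that every arrangement of atoms which can occur does occur somewhere. Bourni, Langford and Tinaglia have arranged their ``atoms'', the Grim hyperplanes, into a large family of convex translators lying in slabs. Such arrangements never model singularities of embedded mean convex flows. We show that they do model singularities of immersed ones.

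For every $k\ge2$ and $n\ge 9k+1$, we construct closed immersed hypersurfaces of positive mean curvature in $\R^{n+1}$ whose flows have a limit flow $\Sigma^k\times\R^{n-k}$, where $\Sigma^k$ is a locally uniformly convex translator in a slab. The squash-down of $\Sigma^k$ can be taken arbitrarily close to any regular circumscribed cone. In particular, flying wings of a dense set of widths are singularity models in every dimension $n\ge19$. The curvature blows up like $(T-t)^{-2/3}$, and Hamilton's Type II rescaling yields a collapsing translator which is not a Grim hyperplane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A singularity of mean curvature flow is studied by magnifying it. The resulting \textsc{limit flows}, or singularity models, are ancient solutions. When the mean curvature is positive, Huisken and Sinestrari \cite{HS1,HS2} showed that limit flows have nonnegative principal curvatures, and that Hamilton's rescaling \cite{Ham} of a Type II singularity yields a translator. These theorems do not require the flow to be embedded.

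By a theorem of Wang \cite{Wa}, a convex ancient solution either sweeps out all of space or lies in a slab. Those of the second kind are exactly the \textsc{collapsing} ones \cite{BLL}. If the flow is embedded, only the first kind can occur \cite{An,HK,SW,Wh}, and this kind has now been classified by Bamler and Lai \cite{BaL}. For immersed flows which are two-convex and of dimension at least three, Bourni and Langford \cite{BL} showed that translating limit flows are rotationally symmetric.

Collapsing solutions are plentiful. They include the ancient pancake \cite{BLT1}, the flying wings or $\Delta$-wings \cite{BLT2,HIMW,SX}, and the solutions which Bourni, Langford and Tinaglia \cite{BLT} built out of polytopes circumscribed about a sphere. Their role in singularity formation has been much less clear. The Grim Reaper resolves the cusps of immersed curves \cite{Ang,AV}. To our knowledge no other convex solution in a slab, apart from its products with lines, has been found in the blow-up of a closed flow.

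This leaves a basic question: \emph{does a closed mean convex flow ever produce a collapsing singularity model other than the Grim hyperplane?} We show that it does. Let $k\ge2$ and $n\ge9k+1$, and let $P\subset\R^k$ be a regular or round cone which circumscribes the unit sphere and contains no line. We construct a closed immersed mean convex flow in $\R^{n+1}$ with a limit flow $\Sigma\times\R^{n-k}$, where $\Sigma\subset\R^{k+1}$ is a locally uniformly convex translator in a slab whose squash-down is as close to $P$ as we please (Theorem \ref{thm:main}). Taking $k=2$ gives flying wings of a dense set of widths in every dimension $n\ge19$ (Corollary \ref{cor:wings}). A singularity theory for immersed mean convex flows must therefore accommodate collapsing translators with arbitrarily many positive principal curvatures.

The mechanism is as follows. Take two nearly parallel sheets $x=\pm\frac\pi2q(\xi)$, and join them by a Grim-shaped edge around a hole in the region $\{q>0\}$. The edge retracts at speed $1/q$, so the hole grows by Huygens' principle for the metric $q^2|d\xi|^2$. Flying wings form where two fronts meet. We arrange for several fronts to reach, all at once, the vertex of
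\[
q=|y|^2-\beta|z|^2\,,\qquad \xi=(y,z)\in\R^k\times\R^{n-k}\,.
\]
The sheets are mean convex when $\Delta q<0$, that is, when $\beta>k/(n-k)$. On the other hand, the fronts must not reach the cone $\{q=0\}$, where the sheets cross, before they reach its vertex. So the rays in $\{z=0\}$ should be stable geodesics. Their second variation is $\int(r^2\dot\zeta^2-2\beta\zeta^2)\,dr$, which by Hardy's inequality is nonnegative exactly when $\beta\le1/8$. The two requirements are compatible when $n>9k$.

No approximate solution is built near the wings, and no linear operator is inverted on them. Barriers give Huygens' principle at every scale larger than the thickness, and convexity of limit flows controls what happens at the thickness itself. The main difficulty is that a dimple in the front, however shallow, could send a ray away from $\{z=0\}$ and into the cone. Barriers cannot detect this. We exclude it by a maximum principle for Jacobi fields, which works precisely when $\beta<1/8$.

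Two things are not proved here. We do not realize $P$ exactly, and we do not show that the bound $n\ge9k+1$ is necessary, although the discussion above suggests that it is.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we collect facts about Jacobi fields, convex ancient solutions, barriers and the metric $|y|^4|dy|^2$. In \S\ref{sec:data} we construct a two-parameter family of initial data and state the a priori estimate (Proposition \ref{prop:apriori}), whose proof occupies the next three sections.

In \S\ref{sec:sheets} we estimate the sheets and prove Huygens' principle for the edge (Proposition \ref{prop:huygens}). In \S\ref{sec:transverse} we exclude dimples (Proposition \ref{prop:transverse}). This reduces the motion of the front to the plane $\{z=0\}$, where it is analysed in \S\ref{sec:front}.

Finally, in \S\ref{sec:models}, we tune the two parameters and identify the limit flows (Theorem \ref{thm:main}).

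\subsection*{Acknowledgements}
The picture of a Grim tip running along two nearly linear sheets is due, for curves, to Angenent and Vel\'azquez \cite{AV}. Tuning unstable parameters by a topological argument follows \cite{AV,Ve}. The squash-down, and the use of Grim-shaped barriers together with Jacobi fields, come from \cite{BLT1,BLT}. Backward characteristics and critical points of distance functions are borrowed from \cite{CS} and \cite{GS}.

\section{Preliminaries}\label{sec:prelim}

Fix $k\ge2$ and $n\ge9k+1$. Points of $\R^{n+1}=\R\times\R^k\times\R^{n-k}$ are written $X=(x,\xi)=(x,y,z)$, and $e_0,e_1,\dots,e_k$ are the coordinate vectors of the first two factors. Our flows satisfy $\partial_tX=-H\nu$, and $\nu_x,\nu_\xi,\nu_y,\nu_z$ are the components of $\nu$. The shape operator $A$ is extended to $\R^{n+1}$ by $A\nu=0$. We write $D$ for Euclidean derivatives and $\nabla,\Delta$ for intrinsic ones.

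\subsection{Jacobi fields}
The components of $X$ solve the heat equation, while $H$ and the components of $\nu$ are annihilated by $\J\doteqdot\partial_t-\Delta-|A|^2$. Hence, for a constant matrix $B$,
\begin{equation}\label{eq:JB}
\J\inner{BX}{\nu}=-2\tr(BA)\,.
\end{equation}
In particular, with $A_{00}\doteqdot\inner{Ae_0}{e_0}$,
\begin{equation}\label{eq:Jx}
\J(x\nu_x)=-2A_{00}\,,\qquad \J\big(\inner{\xi}{\nu}+tH\big)=2A_{00}-H\,.
\end{equation}

On an $O(n-k)$-invariant solution, $\nu_z=\kappa z$, where the smooth function $\kappa$ is the principal curvature along the orbits. For invariant functions $F$ we have $\J(z_1F)=z_1\L F$, where
\[
\L\doteqdot\J-2\nabla\log|z|\cdot\nabla\,.
\]
On $\{z=0\}$ the expression $\nabla\log|z|\cdot\nabla F$ is a pure second derivative of $F$, so the maximum principle holds for $\L$. Given $a,y_0\in\R^k$, the function
\begin{equation}\label{eq:F}
F\doteqdot-\kappa\big(1-\inner{a}{y-y_0}\big)-\inner{a}{\nu}\quad\text{satisfies}\quad\L F=0\,,
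\end{equation}
because $z_1F$ is the normal component of a Killing field.

\subsection{Convex ancient solutions}\label{ssec:convex}
We use the following theorem of Lee, Naff and Zhu \cite[Theorem 1.3]{LNZ}, in the case of bounded curvature.

\begin{theorem}\label{thm:LNZ}
A complete immersed ancient solution in $\R^{n+1}$ with finite entropy, bounded curvature, $H>0$ and $|A|\le CH$ satisfies $A\ge0$.
\end{theorem}

Let $\{\partial\Omega_t\}_{t\le0}$ be a convex ancient solution with bounded curvature. Hamilton's Harnack inequality \cite{Ham} says that the track $\{(X,t):X\in\Omega_t\}$ is convex. So the \textsc{squash-down} $\Omega_\ast\doteqdot\lim_{t\to-\infty}\Omega_t/(-t)$ exists, and is the slice $\{t=-1\}$ of the recession cone of the track. Consequently $\Omega_\ast$ has the same recession cone as each $\Omega_t$. Since $(\nu,H)$ is an outer normal to the track,
\begin{equation}\label{eq:harnack}
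H\ge\inner{p}{\nu}\quad\text{for all }p\in\Omega_\ast\,.
\end{equation}
By the equality case of the Harnack inequality, a locally uniformly convex eternal solution of bounded curvature is a translator if $\partial_tH$ and $\nabla H$ vanish at a common point \cite{Ham}; see also \cite[\S2.2]{BLT}.

If $\Omega_0$ contains a ball of radius $\frac12$ centred at $X_0$, and $X\in\partial\Omega_0$, then $\inner{\nu}{X-X_0}\ge\frac14$ on $\partial\Omega_t\cap B(X,\frac14)$ for all $t\le0$. The interior estimates of Ecker and Huisken \cite{EH} therefore give
\begin{equation}\label{eq:EH}
|A|(X,0)\le C(n,|X-X_0|)\,.
\end{equation}

\subsection{Barriers}\label{ssec:barriers}
The first barrier expresses that a rapidly approaching boundary has little influence ahead of itself.

\begin{lemma}\label{lem:shield}
Let $V>0$ and $d\ge0$. Let $\mathcal Q$ be a compact piece of an $O(n-k)$-invariant solution, $t\in[t_0,t_1]$, whose lateral boundary lies in
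\[
\big\{\dist(\xi,O(n-k)\xi_1)=d+V(t_1-t)\big\}.
\]
Let $h\le1$ be an invariant function on $\mathcal Q$ with $h\le0$ at time $t_0$. Suppose either that $(\partial_t-\Delta)h\le\frac V8|\nabla h|$, or that $(\L+|A|^2)h\le0$ and $|\kappa|\le\frac V{16}$. Then $h\le C_n\mathrm e^{-Vd/8}$ over $(\xi_1,t_1)$.
\end{lemma}
\begin{proof}
Write $\xi_1=(y_\ast,z_\ast)$. Put $\ell=C/V$ and $\zeta(z)=(\ell^2+|z|^2)^{1/2}$, and set
\[
b=\big(\ell^2+|y-y_\ast|^2+(\zeta(z)-\zeta(z_\ast))^2\big)^{1/2}.
\]
Then $|Db|\le1$, $|D^2b|\le C_n/\ell$, and $|\nabla\log|z|\cdot\nabla b|\le1/\ell+|\kappa|$. For $C=C(n)$ large, $\exp\big(\frac V8(b+\ell-d-V(t_1-t))\big)$ is thus a strict supersolution in either case, and it is at least $1$ on the lateral boundary.
\end{proof}

The other barriers are Grim-shaped. Given $v>0$ and $\varphi(\xi,t)$, let $h=\varphi-v^{-1}\log\cos(vx)$. At a point of a solution where $\nabla h=0$ and $Dh\ne0$,
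\[
(\partial_t-\Delta)h=\varphi_t-\tr_{T\M}D^2\varphi-v\,\frac{(1+\tan^2vx)|D\varphi|^2}{\tan^2vx+|D\varphi|^2}\,.
\]
The fraction is at most $1$ if $|D\varphi|\le1$, and equals $1$ if $|D\varphi|=1$. So $h$ cannot acquire a first interior zero in either of the following situations.
\begin{itemize}
\item \textsc{Outer barrier}: $h<0$ initially, $\varphi=R(t)-|\xi-\xi_1|$, $R>0$ and $\dot R<v-n/R$.
\item \textsc{Inner barrier}: $h>0$ initially, $\varphi=(\ell^2+|\xi-\xi_1|^2)^{1/2}-R(t)$, $R>\ell$ and $-\dot R>v+n/\ell$.
\end{itemize}

\subsection{Symmetric cones and their rays}\label{ssec:cones}
Let $\Gamma\subset O(k-1)$ be a closed subgroup acting nontrivially and irreducibly on $e_1^\perp\subset\R^k$. Let $\mathcal O$ be an orbit of unit vectors, and let $\Theta\in(0,\frac\pi2)$. Set
\[
N_0\doteqdot\{\cos\Theta\,e_1+\sin\Theta\,o:o\in\mathcal O\}\,,\qquad P\doteqdot\bigcap_{w\in N_0}\{p\in\R^k:\inner{p}{w}\le1\}\,.
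\]
We call $P$ a \textsc{symmetric cone}. The regular cones of \cite{BLT} which contain no line are symmetric, as are the round cones.

The distance function of the metric $|y|^4|dy|^2$ on $\R^k$ is given by
\begin{equation}\label{eq:dstar}
9d_\ast(y,y')^2=|y|^6+|y'|^6-2|y|^3|y'|^3\cos\min\{3\angle(y,y'),\pi\}\,.
\end{equation}
Since this metric triples angles, we set $\theta=\Theta/3$ and define the set of \textsc{rays}
\[
\mathcal R\doteqdot\{\pm\cos\theta\,e_1+\sin\theta\,o:o\in\mathcal O\}\,.
\]
It is an orbit of $G\doteqdot\{\pm1\}\times\Gamma$, where $-1$ reflects $y_1$. Let $\vartheta(y)$ be the angle from $y$ to $\mathcal R$, and put
\[
\psi(y)\doteqdot\tfrac13|y|^3\cos\min\{3\vartheta(y),\pi\}\,,\qquad\phi_1(y)\doteqdot d_\ast(y,\mathcal R)\,.
\]

A Lipschitz function $\Phi$ is \textsc{noncritical} on a compact set if there is a $\mu>0$ such that each point $y$ of the set admits a unit vector $e$ with $\inner{-D\Phi}{e}\ge\mu|D\Phi|>0$ almost everywhere in $B(y,\mu)$. We shall also use the following \textsc{chord observation}. If $|D\Phi|\le(1+\lambda)m$ near a segment of length $L$, and $\Phi$ drops by at least $(1-\lambda)mL$ along it, then its direction is within $C\sqrt\lambda$ of $-D\Phi/|D\Phi|$ at some point arbitrarily near the segment.

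\begin{lemma}\label{lem:noncritical}
The function $-\psi$ is noncritical on $\{|y|=1,\ \psi\ge0\}$. The function $\phi_1$ is noncritical on compact subsets of $\{\frac13\sin\Theta<\phi_1\le\frac13\}\setminus\{0\}$.
\end{lemma}
\begin{proof}
On both sets $\vartheta\le\frac\pi6$. If $a<\frac\pi2$ is the angle from $y$ to the $y_1$-axis, then $\cos\vartheta=\cos a\cos\theta+h\sin a\sin\theta$, where $h\in[0,1]$ is constant along meridians and continuous off the axis. This is a concave function of $a$ which equals $\cos\theta$ at $a=0$. So $\partial_a\vartheta$ is continuous and positive where $\theta<\vartheta\le\frac\pi6$.

The radial derivative of $\psi$ is continuous, and vanishes only where $\vartheta=\frac\pi6$. The radial derivative of $\phi_1$ is continuous, and vanishes only where $|y|^3=\cos3\vartheta$. There $\phi_1=\frac13\sin3\vartheta$, so $\vartheta>\theta$. At these exceptional points we take $e$ along the meridian, and elsewhere we take it radial.
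\end{proof}

Fix $h_0\in(\frac13\sin\Theta,\frac13)$. Let $\phi_1^\eta$ be the radial mollification of $\phi_1$ at scale $\eta$. Put $S\doteqdot\{\phi_1^\eta\le h_0\}$, and let $\phi_\ast$ be the signed $d_\ast$-distance to $\partial S$, negative in $S$. Outside $S$ we have $|\phi_\ast-(\phi_1-h_0)|\le C\eta$.

\begin{lemma}\label{lem:smoothing}
Given $\eta_1>0$, if $\eta$ is small then $h_0$ is a regular value of $\phi_1^\eta$, and $\phi_\ast$ is noncritical on $\{0\le\phi_\ast\le\phi_\ast(0),\ |y|\ge\eta_1/2\}$.
\end{lemma}
\begin{proof}
For small $\eta$ this set lies in a fixed neighbourhood on which $\phi_1$ is noncritical. Since $D\phi_1^\eta$ is an average of $D\phi_1$, the vector $-D\phi^\eta_1$ makes a uniformly acute angle with the local direction $e$.

Almost everywhere, $D\phi_\ast$ is tangent to a shortest geodesic to $\partial S$. If that geodesic is shorter than $\sqrt\eta$, then $D\phi_\ast$ is almost parallel to $D\phi_1^\eta$ at its foot. Otherwise $\phi_1$ drops by $\sqrt\eta-C\eta$ along its initial piece of length $\sqrt\eta$, and the chord observation applies. In both cases $-D\phi_\ast$ makes a uniformly acute angle with $e$.
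\end{proof}

\section{Perforated double tori}\label{sec:data}

Since $n>9k$, we may fix $\beta$ with $\frac k{n-k}<\beta<\frac18$. Set
\begin{gather*}
c_0\doteqdot\pi\big((n-k)\beta-k\big)>0\,,\qquad\gamma\doteqdot\tfrac1{10}\big(\tfrac14-2\beta\big)>0\,,\\
a_0\doteqdot1-2\beta-2\gamma\,,\qquad b_0\doteqdot\tfrac34+3\gamma\,,
\end{gather*}
and note that $a_0>b_0$. For $e\in\R^k$ with $|e|\le1$, define
\[
W_e(y)\doteqdot\frac{y}{2|y|^2}+\frac{\gamma e}{|y|}\,,\qquad f_e\doteqdot-\kappa-\inner{W_e}{\nu}\,.
\]
On the graph of $u(\xi)$, oriented upwards,
\[
f_e=\nu_x\D_eu\,,\quad\text{where}\quad\D_eu\doteqdot|z|^{-2}\inner{z}{D_zu}+\inner{W_e}{D_yu}\,.
\]
Observe that $\D_e\big(\frac\pi2(|y|^2-\beta|z|^2)\big)\ge\frac\pi2a_0$.

Constants $C,c$ depend only on $n,k,\beta,P$ and $h_0$. We will later fix $\eta$, then a large number $\Lambda$, and last of all a small scale $\e$. Constants $C_\Lambda,c_\Lambda$ may depend on everything except $\e$, and $o(1)$ refers to $\e\to0$. We write $a\asymp b$ for $cb\le a\le Cb$.

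\subsection{Initial data}
Consider the sphere of radius $\frac1\pi+\frac1{\pi\beta}$ in $\R\times\R^k\times\{0\}$ centred at $e_0/\pi$. Let $\mathcal T\cong S^k\times S^{n-k}$ be the boundary of the tube of radius $\frac1{\pi\beta}$ about it. Then $\mathcal T$ is embedded and has $H\ge c_0$. Near the origin it is the graph of $\frac\pi2(|y|^2-\beta|z|^2)+O(|\xi|^4)$, and its outer normal points upwards.

Put $r_0\doteqdot\e\min_S|y|$, so that $c\e\le r_0<\e$. Given $\mathbf s=(s_1,s_2)\in[-\frac13,\frac13]^2$, define $\tau_0$ and $\sigma_0$ by
\[
r_0^3=3\tau_0(1+s_1)\,,\qquad\sigma_0=s_2r_0\,.
\]
Perturb $\mathcal T$ by adding $c_0\tau_0+\frac12\sigma_0y_1^2$, times a fixed radial cut-off, to its graph function. Call the new graph function $U^0$.

The initial \textsc{hole} is
\[
K_0\doteqdot\e\,\big\{(y,z):\phi_1^\eta(y)+C_0|z|^2\le h_0\big\}\,.
\]
Here $C_0$ is so large that $K_0\subset\{|z|\le|y|\}\cap B_{2\e}$, and that $\D_e(\phi_1^\eta+C_0|z|^2)\ge1$ on $\partial K_0/\e$. If $\sd$ is the distance to $K_0$, then $\D_e\sd\ge c_\Lambda/\e$ within distance $c_\Lambda\e$ of $K_0$.

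Let $g(s)=\frac2\pi\arccos\mathrm e^{-\pi s/2}$, modified by a cut-off on $[\e^{-1/4},2\e^{-1/4}]$ so as to equal $1$ beyond. Remove the part of the torus over $K_0$, and near $K_0$ replace $U^0$ by
\[
u_0\doteqdot U^0g(\sd/U^0)\,.
\]
The result $\M_0^+$ meets $\{x=0\}$ orthogonally along its boundary, which we call the \textsc{edge}. Let $\M_0$ be the union of $\M_0^+$ and its reflection in $\{x=0\}$. This is a smooth, closed, connected, immersed hypersurface, invariant under that reflection and under $G\times O(n-k)$. Along the edge, $\nu$ points into the hole.

\begin{lemma}\label{lem:data}
For small $\e$, the hypersurface $\M_0$ has $H>0$, $|A|\le CH$, $|A|\le C\e^{-2}$, $|\nabla^iA|\le C_{\Lambda,i}\e^{-2-2i}$ and entropy at most $C_\Lambda$. Dilated by $\pi/(2U^0)$ about points of the edge, it converges to a Grim hyperplane of width $\pi$ as $\e\to0$. Moreover,
\[
0\le U^0-u_0\le C\e^2\mathrm e^{-c\sd/\e^2}.
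\]
Where $\sd\le|\xi|/40$, we have $f_e>0$ and $f_e\ge\frac\pi2a_0-C\mathrm e^{-c\sd/\e^2}-o(1)$. For each $R$, $f_e\to\infty$ uniformly on $\{\sd\le R\e^2\}$.
\end{lemma}
\begin{proof}
Near $K_0$ we have $U^0\asymp\e^2$, $|DU^0|\le C\e$ and $|D^i\sd|\le C_{\Lambda,i}\e^{1-i}$. With $s=\sd/U^0$, the upper half is given by $\cos(\pi x/2U^0)=\mathrm e^{-\pi s/2}$ for $s\le\e^{-1/4}$. This gives the convergence, and all the curvature bounds where $s\le1$. For $1\le s\le\e^{-1/4}$ we have $g'+(1-g)\le-Cg''$, so
\begin{align*}
D^2u_0&=\frac{g''}{U^0}(D\sd-sDU^0)^{\otimes2}+g'D^2\sd+(g-sg')D^2U^0\\
&=D^2U^0+\frac{g''}{U^0}\big(D\sd\otimes D\sd+o(1)\big).
\end{align*}
As $\tr D^2U^0=-c_0+o(1)$ and $|Du_0|\le C|g''|+C\e$, both $H$ and $|A|$ are comparable to $1+|g''|/U^0$ there. For larger $s$, the difference $u_0-U^0$ is exponentially small in every $C^i$ norm. Area ratios are bounded, since $\M^+_0$ has bounded slope near the origin outside an $O(\e^2)$-neighbourhood of the edge, and curvature $O(\e^{-2})$ inside it.

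The statements about $f_e$ follow from
\[
f_e=\nu_x\big(g'\D_e\sd+(g-sg')\D_eU^0\big)\,,
\]
since $g'>0$ and $g-sg'\ge0$ for $s\le\e^{-1/4}$, and $\nu_xg'$ is bounded below for bounded $s$.
\end{proof}

\subsection{Controlled solutions}
Let $\{\M_t\}$ be the flow of $\M_0$. It retains the symmetries, the inequalities $H>0$ and $|A|\le CH$, and the entropy bound. Suppose that it is smooth up to a time $t_\ast\le\e^3$, and that its edge stays in $B_{5\e}$.

The interior estimates of \cite{EH} then apply to $\M_t^+$ alone, in balls which miss the edge. They give $|\nabla^iA|\le C_i\e^{-1-i}$ outside $B_{7\e}$. So points there move by $O(\e^2)$, and their normals by $O(\e)$. By the maximum principle, the part of $\M^+_t$ in $B_{30\e}$ has $|x|\le C\e^2$, and has $\nu_x>0$ off the edge. By Hopf's lemma $A_{00}$ does not vanish on the edge, so it stays positive.

It follows that the number of points of this part lying over a given $\xi\in B_{20\e}$ changes only when the edge passes over $\xi$, and that it then drops. Hence, over $B_{20\e}$, $\M_t^+$ is the graph of a function $u(\cdot,t)$ on the complement of a smooth compact domain $K_t$. Since $H>0$, we have $u_t<0$ and $K_t$ increases. Define
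\begin{gather*}
r(t)\doteqdot\min\{|y|:(y,0)\in K_t\}\,,\qquad\tau(t)\doteqdot u(0,t)/c_0\,,\\
\sigma(t)\doteqdot(u_{y_1y_1}-u_{y_2y_2})(0,t)\,,\qquad s_1(t)\doteqdot\frac{r^3}{3\tau}-1\,,\qquad s_2(t)\doteqdot\frac\sigma r\,,\\
\varrho(\xi,t)\doteqdot\max\{|\xi|,r(t)\}\,,\qquad\sd(\xi,t)\doteqdot\dist(\xi,K_t)\,.
\end{gather*}
Note that $s_i(0)=s_i$. The \textsc{collar} is the part of the graph where $\sd\le\varrho/100$.

We say that the solution is \textsc{controlled} on $[0,t_\ast]$ if, in addition, the following hold on that interval:
\begin{itemize}
\item[(C1)] $K_t\subset\{|z|^2\le3|y|^2,\ r(t)/2\le|\xi|\le5\e\}$;
\item[(C2)] $|A|\le\Lambda\varrho^{-2}$ on the graph over $B_{10\e}$;
\item[(C3)] $f_e\ge0$ on the collar, for all $|e|\le1$;
\item[(C4)] $|s_1|\le\frac12$ and $|s_2|\le\frac12$.
\end{itemize}

\begin{proposition}\label{prop:apriori}
For $\eta$ small, then $\Lambda$ large, then $\e$ small, the following holds. If the solution is controlled on $[0,t_\ast]$, then $t_\ast<\e^3$ and the inequalities in {\rm(C1)--(C3)} are strict.
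\end{proposition}

Until the end of \S\ref{sec:front}, the solution is assumed to be controlled on $[0,t_\ast]$. By (C2), Lemma \ref{lem:data} and the local derivative estimates,
\begin{equation}\label{eq:shi}
|\nabla^iA|\le C_{\Lambda,i}\,\varrho^{-2-2i}\quad\text{over }B_{10\e}\,.
\end{equation}

\section{Sheets and edges}\label{sec:sheets}

All the estimates of this section concern $|\xi|\le10\e$. We begin by showing that the edge has almost no effect on the sheets ahead of it.

\begin{lemma}\label{lem:sheets}
We have $\tau'=-1+O(\e)$ and $|\sigma'|\le C$. There is a quadratic form $q=\alpha|y|^2-\beta'|z|^2$, with $|\alpha-1|+|\beta'-\beta|\le C\e$, such that $u\le\frac\pi2q+C\varrho^3$. On the collar, $u\ge0$ and $q\asymp\varrho^2\asymp|\xi|^2$.
\end{lemma}
\begin{proof}
Let $U$ be an entire graphical solution with bounded derivatives. Then $(\partial_t-\Delta)(x-U)$ is the difference of the traces of $D^2U$ over the tangent spaces of $\M_t$ and of the graph of $U$. Hence
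\[
|(\partial_t-\Delta)(x-U)|\le C|\nabla(x-U)|\,,
\]
and Lemma \ref{lem:shield} applies to $\pm(x-U)$ when $V$ is large.

Let $R_j=2^{-j}\e$, and define the times $t^j\le t_\ast$ by $\tau(t^j)=8^{-j}\tau_0$. By (C1) and (C4), there is a $c_1>0$ such that $B_{2c_1R_j}$ misses the hole until time $t^{j+1}$. We may assume that $u_0=U^0$ on $B_{2c_1\e}$. We construct symmetric entire solutions $U^j$, defined for $t^j\le t\le\e^3$, such that
\[
U^j=u\ \text{ on }B_{2c_1R_j}\text{ at time }t^j\,,\qquad\|U^{j+1}-U^j\|_{C^{5,1/2}}\le R_j^{10}\,.
\]
To start, extend $U^0$ from a fixed ball to $\R^n$ with compact support, and let it evolve. Suppose that $U^0,\dots,U^j$ have been found. Then $U^j_t(0,\cdot)=-c_0+O(\e)$. For any time $t\le\min\{t^{j+1},t_\ast\}$ with $0\le t-t^j\le CR_j^3$, Lemma \ref{lem:shield} with $V=cR_j^{-2}$ and $d=cR_j$ gives
\[
|u-U^j|\le C\mathrm e^{-c/R_j}\quad\text{on }B_{1.8c_1R_j}\,.
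\]
Evaluating at the origin shows that $\min\{t^{j+1},t_\ast\}-t^j\le CR_j^3$. Interpolation with \eqref{eq:shi} gives exponentially small bounds for all derivatives of $u-U^j$ on $B_{1.5c_1R_j}$. Let $U^{j+1}$ be the solution which equals $U^j+\chi(u-U^j)$ at time $t^{j+1}$, where the radial cut-off $\chi$ is supported in this ball and equals $1$ on $B_{c_1R_j}$. The required bound follows from Lipschitz dependence on initial data.

By telescoping, the derivatives of $u$ and $U^j$ up to order four differ at the origin by $O(R_j^9)$ for all $t\ge t^j$. The bounds for $\tau'$ and $\sigma'$ follow. By symmetry, $Du(0,t)=0$, and $D^2u(0,t)$ is a multiple of the identity on each of $\R e_1$, $e_1^\perp$ and $\R^{n-k}$. Define $q$ by letting $\frac\pi2D^2q$ be $D^2u(0,t_\ast)$, with $u_{y_1y_1}$ replaced by $u_{y_2y_2}$.

Given $(\xi,t)$, write $\varrho=\varrho(\xi,t)$. Let $j$ be the largest index with $c_1R_j\ge\varrho$, or $j=0$ if there is none. Then $R_j\asymp\varrho$, $t^j\le t$ and $t_\ast-t^j\le C\varrho^3$. Also $|\sigma(t_\ast)|\le\varrho$ by (C4). So Taylor's theorem gives
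\begin{equation}\label{eq:taylor}
|D^i(U^j-\tfrac\pi2q)|\le C\varrho^{3-i}\quad\text{on }B_{2\varrho}\times[t^j,t]\,,\qquad i=0,1,2\,.
\end{equation}
Since $u(\xi,t)\le u(\xi,t^j)\le U^j(\xi,t^j)$, the upper bound for $u$ follows.

Now let $V=c\varrho^{-2}$, with $c$ so small that $V(t-t^j)\le\varrho/400$, and let $d\le\varrho/400$. Lemma \ref{lem:shield}, together with Lemma \ref{lem:data} when $j=0$, shows that
\begin{equation}\label{eq:shielded}
\begin{gathered}
\text{if }\ \sd(\xi,t')\ge2\big(d+V(t-t')\big)\ \text{ for all }t'\in[t^j,t]\,,\\
\text{then }\ |u-U^j|(\xi,t)\le C(m+\varrho^2)\,\mathrm e^{-cd/\varrho^2},
\end{gathered}
\end{equation}
where $m\le1$ is the supremum of $|u-U^j|$ on the corresponding set $\mathcal Q$. Outside the collar we may take $d=\varrho/400$, and so $|u-\frac\pi2q|\le C\varrho^3$ there.

The set $\{|z|^2\le4|y|^2,\ r/4\le|\xi|\le6\e\}$ contains the collar, and $q\asymp\varrho^2\asymp|\xi|^2$ on it. Its boundary lies outside the collar, so $u>0$ on that boundary. Since $u$ is a supersolution of the minimal surface equation and vanishes on the edge, $u\ge0$ on the whole set.
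\end{proof}

Consider a sequence of controlled solutions, and points $\xi_i\in\partial K_{t_i}$ with $\xi_i\to0$. Translate $(\xi_i,t_i)$ to the origin and dilate parabolically by $1/q(\xi_i)$. By \eqref{eq:shi}, a subsequence of the pointed immersions converges to a complete connected solution with bounded curvature. We call it an \textsc{edge limit}.

\begin{lemma}\label{lem:edge}
Every edge limit bounds convex bodies $\Omega_t\subset\{|x|\le\frac\pi2\}$, and has $H>0$. It is either ancient, or a Grim hyperplane of width $\pi$ which starts at a finite time. The rescaled holes converge to the closure of the complement of $D_t\doteqdot\Omega_t\cap\{x=0\}$. Moreover, for each $R$ and small $\e$,
\begin{equation}\label{eq:Hlower}
H\ge c_{\Lambda,R}\,\varrho^{-2}\quad\text{where }\sd\le R\varrho^2\,.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sheets}, the limit lies in the slab. It has a horizontal normal along its edge, so it is not flat. Since $|A|\le CH$, the strong maximum principle gives $H>0$. By contradiction, this already proves \eqref{eq:Hlower} on the edge.

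If the rescaled initial times stay bounded, the limit starts from a Grim hyperplane, and remains one by uniqueness \cite{CY}. Otherwise Theorem \ref{thm:LNZ} gives $A\ge0$. By \cite{HN,Sa}, each timeslice then bounds a convex body or is a cylinder over a plane curve. In the second case the curve is the double of a concave graph, so it too is convex.

A point in the interior of $D_t$ is eventually covered by the rescaled graphs. In the ancient case the edge moves at a speed bounded below, so $D_t$ exhausts $\R^n$ as $t\to-\infty$. Hence a point outside $D_t$ was crossed by the edge before time $t$, and it lies in the rescaled holes for large $i$. In the other case it was either crossed or lay in the hole from the start. The general case of \eqref{eq:Hlower} now follows by contradiction.
\end{proof}

Given a point at distance $\rho$ from the origin and a length $L$, set
\[
\ell\doteqdot\rho\sqrt L\,,\qquad\omega\doteqdot\frac{\ell}{L}+\frac L\rho\,.
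\]
We call $L$ \textsc{admissible} if $L_0\rho^2\le L\le\rho/L_0$, for a large constant $L_0$ which is independent of $\eta$ and $\Lambda$. Then $\omega$ is small, $\rho\le\omega$ and $\rho^2\log(1/\omega)\le\ell$. It is important that the constants in the next three statements, other than those marked $C_\Lambda$, do not depend on $\Lambda$.

\begin{lemma}\label{lem:expand}
Let $\xi'\in K_{t'}$, let $L$ be admissible for $\rho=|\xi'|$, and suppose that $0\le t-t'\le Lq(\xi')$. Then $K_t$ contains the ball about $\xi'$ of radius $(t-t')/q(\xi')-C\omega L$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sheets}, from time $t'$ on we have $|x|\le w\doteqdot\frac\pi2q(\xi')(1+C\omega)$ over $B(\xi',4L)$. Given a constant $C_1$, if $\e$ is small then the convexity in Lemma \ref{lem:edge} provides a ball $B(\xi_1,C_1\rho^2)\subset K_{t'}$ with $|\xi_1-\xi'|\le3C_1\rho^2$.

We use outer barriers over $B(\xi_1,3L)$. They are negative on the lateral boundary as long as $R\le2L$. First take $v=\pi/(4w)$ and $\dot R=v/2$. For a suitable $C_1$ we can start with $R=4n/v$. For any $C_2$, the hole then contains $B(\xi_1,C_2\ell)$ after a time at most $CC_2\rho^2\ell$.

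Next take $v=\pi/(2w(1+\omega))$ and $\dot R=v-2n/\ell$. Since $-v^{-1}\log\cos(vw)\le C\ell$, for a suitable $C_2$ we can start with $R=\ell$. At time $t$ no point of the solution lies over $B(\xi_1,R(t))$, and $R(t)\ge(t-t')/q(\xi')-C\omega L$.
\end{proof}

\begin{lemma}\label{lem:thickness}
We have
\[
|u-\tfrac\pi2q|\le C\varrho^2\big(\varrho+\mathrm e^{-c\sd/\varrho^2}\big)\,.
\]
Where $\sd\ge C_\Lambda\varrho^2$ and $|\xi|\le9\e$, we also have, for $i=1,2$,
\[
|D^i(u-\tfrac\pi2q)|\le C\varrho^{3-i}+C_\Lambda\varrho^{2-2i}\mathrm e^{-c\sd/\varrho^2}\,.
\]
\end{lemma}
\begin{proof}
Applying Lemma \ref{lem:expand} at the point of $K_{t'}$ nearest to $\xi\notin K_t$ gives, for $t'\le t$,
\begin{equation}\label{eq:cone}
\sd(\xi,t')\ge\min\big\{c\varrho,\ \sd(\xi,t)+c\varrho^{-2}(t-t')-C\varrho^2\big\}\,,
\end{equation}
where $\varrho=\varrho(\xi,t)$. We know from Lemma \ref{lem:sheets} and its proof that $|u|\le C\varrho^2$. So if $\sd\ge C\varrho^2$, we may use \eqref{eq:shielded} with $m\le C\varrho^2$ and $d=c\,\sd$. This gives $|u-U^j|\le C\varrho^2\mathrm e^{-c\sd/\varrho^2}$, a bound which is trivial for smaller $\sd$. Now interpolate with \eqref{eq:shi} on balls of radius $\varrho^2$, and use \eqref{eq:taylor}.
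\end{proof}

It is convenient to define $K_t$ for $t\in[-\eta_2\e^3,0)$ as well, as the set of points of $K_0$ at distance at least $-t$ from $\partial K_0$ in the metric $q^2|d\xi|^2$. We choose $\eta_2>0$, independently of $\e$ and $\Lambda$, so small that these sets are smooth and still satisfy $f_0>0$ on their boundaries.

\begin{proposition}[Huygens' principle]\label{prop:huygens}
Let $\xi\in\partial K_t$, let $L$ be admissible for $\rho=|\xi|$, and suppose that $0\le t-t'\le Lq(\xi)$. Then
\[
\left|\sd(\xi,t')-\frac{t-t'}{q(\xi)}\right|\le C\omega L=C\left(\rho\sqrt L+\frac{L^2}\rho\right).
\]
\end{proposition}
\begin{proof}
For $t\le0$ this holds because $q$ varies by a factor $1+O(L/\rho)$ on $B(\xi,2L)$. By concatenation we may therefore assume that $t'\ge0$. The lower bound for $\sd$ is Lemma \ref{lem:expand}.

Suppose that $\sd(\xi,t')\ge R'+\ell$, where $R'=(t-t')/q(\xi)+C_1\omega L$. By Lemma \ref{lem:thickness}, $u(\cdot,t')\ge\frac\pi2q(\xi)(1-C\omega)$ on $B(\xi,R')$. So we may use the inner barrier centred at $\xi$ with
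\[
v=\frac1{q(\xi)(1-2C\omega)}\,,\qquad R(t')=R'\,,\qquad-\dot R=v+\frac{2n}\ell\,.
\]
If $C_1$ is large, then $R(t)>\ell$. So $h<0$ at $(0,\xi)$ at time $t$, which is absurd since this point lies on $\M_t$.
\end{proof}

\section{Transverse monotonicity}\label{sec:transverse}

We now improve (C3). This is where the inequality $\beta<\frac18$ is needed, in the form $a_0>b_0$.

\begin{proposition}\label{prop:transverse}
If $\e$ is small, then $f_e>0$ on the collar for all $|e|\le1$.
\end{proposition}
\begin{proof}
Fix a point of the collar, lying over $(\xi_0,t_0)$ with $\xi_0=(y_0,z_0)$, and put $\rho=|\xi_0|$. Let $F$ be given by \eqref{eq:F} with $a=W_e(y_0)$. Then $\L F=0$, and $F=f_e$ at the chosen point. Moreover,
\[
F=\big(1-\inner a{y-y_0}\big)f_e+\inner{\big(1-\inner a{y-y_0}\big)W_e(y)-a}{\nu}.
\]
Dilate parabolically by $1/q(\xi_0)$, and move $(y_0,t_0)$ to the origin. We keep the values of $F$ and $f_e$, while all other quantities now refer to the dilated flow. For $|y|\le c/\rho$, the identity becomes
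\begin{equation}\label{eq:Ff}
F=\big(1+O(\rho|y|)\big)f_e+\inner{By}{\nu}+O\big(\rho|y|^2|\nu_\xi|\big)\,,
\end{equation}
where $B=q(\xi_0)\big(DW_e(y_0)-a\otimes a\big)$. Since $q(\xi_0)\le\alpha|y_0|^2$,
\begin{equation}\label{eq:B}
\inner{Bv}v\ge-\alpha\big(\tfrac12+\gamma+(\tfrac12+\gamma)^2\big)|v|^2\ge-b_0|v|^2\,.
\end{equation}

\begin{claim}\label{claim:tail}
On the collar, $f_e\ge\frac\pi2a_0-C_\Lambda\mathrm e^{-c\sd/\varrho^2}-o(1)$, in the original units.
\end{claim}
\begin{proof}
Where $\sd\ge\varrho^{7/4}$ this follows from Lemma \ref{lem:thickness}. At time zero it follows from Lemma \ref{lem:data}, and where $\sd\le C_\Lambda\varrho^2$ it follows from (C3). So, in the dilated units, let the chosen point be at distance $d$ from the hole, with $C_\Lambda\le d\le C\rho^{-1/4}$.

Take the set $\mathcal Q$ of Lemma \ref{lem:shield} with parameters $d/4$ and $V=c$. Start it at time $-C\rho^{-1/4}$, or at the initial time if that is later. By \eqref{eq:cone}, $\sd\ge c(d+|t|)$ on $\mathcal Q$. So, for $C$ large, the first slice of $\mathcal Q$ is covered by the cases already treated. By Proposition \ref{prop:huygens}, $\mathcal Q$ lies in the collar. By Lemma \ref{lem:thickness},
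\[
|\nu_\xi|+|A|\le C_\Lambda\big(\mathrm e^{-c(d+|t|)}+\rho\big)\quad\text{on }\mathcal Q\,.
\]
Put $\varpi=C_\Lambda\mathrm e^{-cd}+o(1)$. Then \eqref{eq:Ff} and (C3) give $F\ge-\varpi$ on $\mathcal Q$, and $F\ge\frac\pi2a_0-\varpi$ on its first slice. Also
\[
(\L+|A|^2)F=|A|^2F\ge-\varpi|A|^2\,,\qquad\int\sup|A|^2\,dt\le C_\Lambda\,.
\]
The claim follows by applying Lemma \ref{lem:shield} to a constant multiple of $\frac\pi2a_0-F-\varpi-\varpi\int^t\sup|A|^2$.
\end{proof}

Suppose now that $f_e=0$ at the chosen point, along a sequence of solutions with $\e\to0$. By the claim, the point stays at bounded distance from the edge after dilation. So we may pass to an edge limit, and assume that $B$ converges. If the limit is a Grim hyperplane starting at a finite time, we extend it to all earlier times.

If the dilated $|z_0|$ tends to infinity, we translate $z_0$ to the origin, and then $\L$ converges to $\J$. Otherwise we do not translate in $z$. In that case (C3) gives $\kappa\le C\rho$, so convexity forces $\kappa=0$ on the limit. The limit is then a product with $\R^{n-k}$, and $\L=\J$ on functions which are independent of $z$. In both cases $\inner\xi\nu=0$ at the limit of the chosen points.

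Fix $a'\in(b_0,a_0)$. By \eqref{eq:Ff}, (C3), Claim \ref{claim:tail} and \eqref{eq:Hlower}, there is a constant $C_1$ such that
\begin{equation}\label{eq:Flower}
F\ge\inner{By}\nu+a'x\nu_x-C_1H-o(1)
\end{equation}
on each compact set. Choose $C_2$ so that $\exp\big((1+|\xi|^2)^{1/2}+C_2t\big)$ is a supersolution of the limiting operator, and set $R=C_2+2$. For large $T'$, define
\begin{align*}
\chi\doteqdot{}&T'^2\exp\big((1+|\xi|^2)^{1/2}-RT'+C_2(t+T')\big)\,,\\
\Psi\doteqdot{}&\inner{By}\nu+a'x\nu_x+(a'+b_0)\big(\inner\xi\nu+tH\big)\\
&+\tfrac12(a'-b_0)\big(t+\tfrac12T'\big)H-\chi\,.
\end{align*}
Since $A\ge0$ on the limit, \eqref{eq:JB} and \eqref{eq:B} give $\J\inner{By}\nu\le2b_0(H-A_{00})$. When we add \eqref{eq:Jx}, the terms in $A_{00}$ cancel, and the limiting operator satisfies
\[
\L\Psi\le(b_0-a')H+\tfrac12(a'-b_0)H<0\,.
\]

We compare $F$ with $\Psi$ on $\{|\xi|\le RT',\ -T'\le t\le0\}$. On the lateral boundary, $\chi\ge T'^2$ while the other terms are $O(T')$. So $\Psi$ lies strictly below the bound \eqref{eq:Flower} there.

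On the initial slice, $\xi/T'$ is within a distance $o_{T'}(1)$ of $\Omega_\ast$, where $o_{T'}(1)\to0$ as $T'\to\infty$. By \eqref{eq:Hlower}, $\Omega_\ast$ contains a ball about the origin in $\{x=0\}$. So \eqref{eq:harnack} gives first $|\nu_\xi|\le C_\Lambda H$, and then
\[
\inner\xi\nu-T'H\le o_{T'}(1)\,T'H\,.
\]
The term $-\frac14(a'-b_0)T'H$ therefore puts $\Psi$ strictly below the bound \eqref{eq:Flower} on this slice too. If the approximating flows begin later than $-T'$, we start the comparison at their initial time instead. There $F\to+\infty$, by Lemma \ref{lem:data}.

Finally, at the chosen point $\Psi\ge\frac14(a'-b_0)T'H-\chi>0$, for $T'$ large. Fix such a $T'$. All these strict inequalities pass to the approximating flows, with $\Psi$ defined by the same formula. The maximum principle then gives $F>0$ at the chosen point, a contradiction.
\end{proof}

Condition (C3) allows us to push the hole onto the plane $\{z=0\}$. Define
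\[
\Pi(y,z)\doteqdot\big(|y|^2-\tfrac12|z|^2\big)^{1/2}\,\frac y{|y|}\,,\qquad Z\doteqdot\Big(-\frac{|z|^2}{2|y|^2}\,y,\,-z\Big)\,.
\]

\begin{corollary}\label{cor:project}
We have $K_t\subset\{|y|^2-\frac12|z|^2\ge r(t)^2\}$ and $\Pi(K_t)\subset K_t$. For each $\lambda>0$ there is a $\mu>0$, independent of $\Lambda$, such that $\inner Z\nu\ge\mu|Z|$ on the part of the edge where $|z|\ge\lambda^2|y|/2$.
\end{corollary}
\begin{proof}
On the edge, $\inner Z\nu=|z|^2f_0\ge\gamma|z|^2|\nu_y|/|y|$, as we see by taking $e$ in the direction of $\nu_y$. So $K_t$ is invariant under the forward flow of $Z$. This flow preserves $y/|y|$ and $|y|^2-\frac12|z|^2$, and sends $z$ to zero. The first two statements follow. For the last, combine the inequality above with $|\inner Z\nu|\ge|z||\nu_z|-\frac{|z|^2}{2|y|}|\nu_y|$ and $|\nu_y|^2+|\nu_z|^2=1$.
\end{proof}

\section{The planar front}\label{sec:front}

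After a parabolic dilation by $\alpha=1+O(\e)$, we may assume in this section that $\alpha=1$. The metric $q^2|d\xi|^2$ then restricts to $|y|^4|dy|^2$ on $\{z=0\}$.

For $y\in K_{t_\ast}\setminus K_0$ in this plane, let $\phi(y)$ be the time at which the edge reaches $y$. Put $\phi=t_\ast$ outside $K_{t_\ast}$, and $\phi=\e^3\phi_\ast(\cdot/\e)$ in $K_0$. Set
\[
T_\ast\doteqdot t_\ast+\tfrac13r(t_\ast)^3\,,\qquad E(y)\doteqdot\phi(y)+\tfrac13|y|^3-T_\ast\,.
\]

\begin{lemma}\label{lem:planar}
The following hold in the plane $\{z=0\}$.
\begin{enumerate}
\item For $0\le t\le t_\ast$, $|t+\frac13r(t)^3-T_\ast|\le Cr(t)^{10/3}$.
\item If $y'\in K_{t_\ast}$, $\phi(y')\ge0$ and $|y|,|y'|\le R\le10\e$, then
\[
\phi(y)\le\phi(y')+d_\ast(y,y')+CR^{10/3}\,.
\]
\item Each $y\in K_{t_\ast}$ begins a finite chain in $K_{t_\ast}$ which ends in $K_0$, and whose consecutive points $y',y''$ satisfy $|y''-y'|\le2|y'|^{4/3}$ and
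\[
d_\ast(y',y'')\le\big(1+C|y'|^{1/3}\big)\big(\phi(y')-\phi(y'')\big)\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use Proposition \ref{prop:huygens} with $L=\rho^{4/3}$, for which $\omega\le C\rho^{1/3}$.

Given $y'\in\partial K_t$, let $\xi''$ be a nearest point of $K_{t-L|y'|^2}$, and put $y''=\Pi\xi''$. Then $y''$ lies in the same set, by Corollary \ref{cor:project}. It differs from the $y$-component of $\xi''$ by $O(L^2/\rho)$, so $|y''-y'|\le L(1+C\omega)$. Iterating proves (3).

For (2), follow a shortest geodesic from $y'$ to $y$, which stays in $B_R$, in steps of length $L$. By Lemma \ref{lem:expand}, each step is swept in a time at most $\rho^2L(1+C\omega)$, unless the time $t_\ast$ is reached first.

Applying the same two estimates at points nearest the origin gives $r(t-Lr^2)=r+L(1+O(r^{1/3}))$, where $r=r(t)$. Summing over steps proves (1).
\end{proof}

We say that $\Phi$ \textsc{approximates} $\phi$ within $\delta'$ on a set if $\phi\le\Phi+\delta'$ on the set, and $\phi\ge\Phi-\delta'$ on its intersection with $K_{t_\ast}$.

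\begin{lemma}\label{lem:models}
The function $\e^3\phi_\ast(\cdot/\e)$ approximates $\phi$ within $C\e^{10/3}$ on $B_{10\e}$. Given $\lambda>0$, there is an $\eta_1>0$ such that, if $\eta$ and then $\e$ are small, $T_\ast-\psi$ approximates $\phi$ within $\lambda^2|y|^3$ on $\{r(t_\ast)/2\le|y|\le2\eta_1\e\}$.
\end{lemma}
\begin{proof}
The first statement is immediate from (2) and (3). By (1), $E\ge-C|y|^{10/3}$ on $K_{t_\ast}\setminus K_0$. Also by (1), each sphere $\{|y|=R\}$ with $r(t_\ast)\le R\le r_0$ contains a point of $K_{t_\ast}$ at which $E\le CR^{10/3}$.

Let $y'$ precede $y''$ in a chain which stays in $B_R\setminus K_0$ between them. Then $\phi(y')-\phi(y'')\le T_\ast-\phi(y'')\le CR^3$, so (3) gives
\begin{equation}\label{eq:excess}
E(y'')+\Big[d_\ast(y',y'')-\tfrac13\big(|y''|^3-|y'|^3\big)\Big]\le E(y')+CR^{10/3}\,.
\end{equation}
The bracket is nonnegative. By \eqref{eq:dstar}, it is at least $c|y'|^3\angle(y',y'')^2$ when $|y''|\ge\frac32|y'|$.

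Take $y\in K_{t_\ast}$ with $|y|\le r_0/2$. Let $y^j$ be the first point of its chain with norm at least $2^j|y|$, for $j=0,\dots,J$, where $r_0/4<2^J|y|\le r_0/2$. By \eqref{eq:excess},
\[
E(y^j)\le E(y)+C|y^j|^{10/3}\,,\qquad\angle(y^j,y^{j+1})^2\le C\Big(\frac{E(y)_+}{|y^j|^3}+|y^j|^{1/3}\Big).
\]
On the other hand, the first statement, (1) and \eqref{eq:dstar} give
\[
\e^{-3}E(y^J)\ge\phi_1(y^J/\e)+\tfrac13|y^J/\e|^3-\tfrac13-C\eta-o(1)\ge c\,\vartheta(y^J)^2-C\eta-o(1)\,.
\]
Summing the angles, we obtain
\begin{equation}\label{eq:localize}
\vartheta(y)^2\le C\big(E(y)_+/|y|^3+\eta\big)+o(1)\,.
\end{equation}

Fix a large $M$, and choose $\eta_1$ so that $8M\eta_1\e\le r_0$. If $M|y|\le|y'|\le2M|y|$, then \eqref{eq:dstar} gives
\begin{equation}\label{eq:busemann}
0\le d_\ast(y,y')-\tfrac13|y'|^3+\tfrac13|y|^3\cos\min\{3\angle(y,y'),\pi\}\le CM^{-3}|y|^3\,.
\end{equation}
For the lower bound on $\phi$, let $y\in K_{t_\ast}$, and let $y'$ be the first point of its chain with $|y'|\ge M|y|$. Since $E(y)\le\frac13|y|^3$, \eqref{eq:excess} and \eqref{eq:localize} give $\vartheta(y')\le C(M^{-3/2}+\sqrt\eta)+o(1)$. By \eqref{eq:excess} and \eqref{eq:busemann},
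\[
\phi(y)\ge T_\ast-\tfrac13|y'|^3+d_\ast(y,y')-o(1)|y|^3\ge T_\ast-\psi(y)-\big(C\vartheta(y')+o(1)\big)|y|^3\,.
\]
For the upper bound, choose $y'\in K_{t_\ast}$ with $|y'|=M|y|$ and $E(y')\le C|y'|^{10/3}$. Then $\vartheta(y')\le C\sqrt\eta+o(1)$ by \eqref{eq:localize}. Since $G$ is transitive on $\mathcal R$, we may assume that $y'$ is this close in direction to a ray nearest $y$. Now (2) and \eqref{eq:busemann} give
\[
\phi(y)\le T_\ast-\psi(y)+\big(CM^{-3}+C\sqrt\eta+o(1)\big)|y|^3\,.\qedhere
\]
\end{proof}

Next we pass from the scale $\rho$ of the front down to the scale $\rho^2$ of the edge. This is possible because the errors in Huygens' principle are summable over the scales in between.

\begin{lemma}\label{lem:squash}
Let $\lambda$ be small, and consider an ancient edge limit based at $(\xi_i,t_i)$, where $\xi_i=(y_i,z_i)$ and $|z_i|\le\lambda^2|y_i|$. Suppose that the holes are defined back to time $t_i-C\lambda|y_i|^3$. Suppose also that $\Phi_i$ satisfies $|D\Phi_i|\le|y|^2$, and approximates $\phi$ within $C\lambda^2|y_i|^3$, on $B(y_i,2\lambda|y_i|)$. Then
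\[
\Omega_\ast=\bigcap_{w\in N}\{p\in\R^n:\inner pw\le1\}\,,
\]
where each unit vector $w\in N$ lies within $C\sqrt\lambda$ of a limit of values of $-D\Phi_i/|D\Phi_i|$ on these balls.
\end{lemma}
\begin{proof}
Put $\rho=|\xi_i|$ and $q=q(\xi_i)$. Let $\xi^0\in\partial K_{t^{(0)}}$ be at bounded distance from the base point after rescaling, and let $L=L'q$ with $L'$ large. Set $L_j=2^jL$ and $t^{(j+1)}=t^{(j)}-L_jq$, and let $\xi^{j+1}$ be a point of $K_{t^{(j+1)}}$ nearest to $\xi^j$. Stop at an index $J$ for which $\bar L\doteqdot\sum_{j<J}L_j$ lies in $[\lambda\rho/4,\lambda\rho]$. Write $\omega_j$ for the value of $\omega$ at $L_j$. By Proposition \ref{prop:huygens},
\[
|\xi^{j+1}-\xi^j|=L_j\big(1+O(\omega_j)\big)\,,\qquad|\xi^{j+2}-\xi^j|\ge(L_j+L_{j+1})(1-C\omega_j)\,.
\]
So consecutive steps make an angle at most $C\sqrt{\omega_j}$. Summing, the first step and the chord $\xi^J-\xi^0$ make an angle at most $C(L'^{-1/4}+\sqrt\lambda)$. The chord has length $\bar L(1+O(\lambda))$.

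Let $y^0$ and $y^J$ be the $y$-components of $\xi^0$ and $\xi^J$. Since $\Pi\xi^J\in K_{t^{(J)}}$ and $|\Pi\xi^J-y^J|\le C\lambda^2\rho$,
\[
\Phi_i(y^J)\le t^{(0)}-\bar Lq+C\lambda^2\rho^3\,.
\]
Since $|y^0-\xi^0|\le2\lambda^2\rho$, Proposition \ref{prop:huygens} gives $\phi(y^0)\ge t^{(0)}-C\lambda^2\rho^3$, and hence the same bound for $\Phi_i(y^0)$. The chord observation now shows that the direction of the chord is within $C\sqrt\lambda$ of a value of $-D\Phi_i/|D\Phi_i|$.

Now let $p$ be a regular point of $\partial\Omega_\ast$ in $\R^n$, with outer normal $w$, and let $\varkappa\in(0,1)$. Apply the above with $L'=\varkappa T'$, at points which converge to a point $\xi_{T'}\in\partial D_{-T'}$, chosen so that $\xi_{T'}/T'\to p$. Let $i\to\infty$ and then $T'\to\infty$. We find that $p$ is at distance $\varkappa$ from $\partial((1+\varkappa)\Omega_\ast)$, and that this distance is attained in a direction $w_\varkappa$ with the asserted property. If $h$ is the support function of $\Omega_\ast$, then
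\[
(1+\varkappa)h(w_\varkappa)-\inner p{w_\varkappa}=\varkappa\le\varkappa h(w)\,.
\]
Thus $h(w_\varkappa)\le1\le h(w)$, and $h(w_\varkappa)-\inner p{w_\varkappa}\to0$ as $\varkappa\to0$. Since $p$ is regular and $h$ is lower semicontinuous, $w_\varkappa\to w$ and $h(w)=1$. This proves the lemma, because the halfspaces supporting $\Omega_\ast$ at its regular points determine it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Condition (C3) is strict by Proposition \ref{prop:transverse}. By Lemma \ref{lem:sheets}, $t_\ast\le(1+o(1))\tau_0<\e^3$. By Corollary \ref{cor:project}, the first two inequalities in (C1) are strict, and $q\ge|\xi|^2/5$ on $K_t$. So Proposition \ref{prop:huygens} gives $\max_{K_t}|\xi|^3\le8\e^3+16\e^3$, which improves the third.

It remains to improve (C2). Choose $\lambda$ so small that $C\sqrt\lambda$ is less than half the noncriticality constant of $-\psi$. Then choose $\eta_1$ and $\eta$ as in Lemmas \ref{lem:models} and \ref{lem:smoothing}. Finally, choose $\lambda'\le\lambda$ small in terms of $\eta_1$, $\eta_2$ and the noncriticality constant of $\phi_\ast$. None of these choices depends on $\Lambda$.

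We claim that, for every ancient edge limit with $\e\to0$, the recession cone of $D_0$ contains a round cone whose angle is independent of $\Lambda$. After passing to a subsequence, there are three cases.
\begin{itemize}
\item If $|z_i|\ge\lambda'^2|y_i|$, then all normals to $\partial D_0$ lie in a fixed cap, by Corollary \ref{cor:project}.
\item If $|z_i|\le\lambda'^2|y_i|$ and $|y_i|\le\eta_1\e$, we apply Lemma \ref{lem:squash} with $\Phi=T_\ast-\psi$ and the constant $\lambda$. Since $\Pi\xi_i\in K_{t_\ast}$, Lemma \ref{lem:models} gives $\psi(y_i)\ge-C\lambda^2|y_i|^3$. So, by Lemma \ref{lem:noncritical}, $N$ lies in a fixed cap.
\item If $|z_i|\le\lambda'^2|y_i|$ and $|y_i|\ge\eta_1\e$, we use $\Phi=\e^3\phi_\ast(\cdot/\e)$ and the constant $\lambda'$. Here $\phi_\ast(y_i/\e)$ is within $C\lambda'^2+o(1)$ of $[0,\phi_\ast(0)]$. So, by Lemma \ref{lem:smoothing}, $N$ lies in a fixed cap.
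\end{itemize}
Each cap has radius less than $\frac\pi2$. Since $D_0$ and $\Omega_\ast$ have the same recession cone, the claim follows.

By Lemma \ref{lem:thickness}, the upper half of the limit satisfies $u\ge\frac\pi2-C\mathrm e^{-c\sd}$. Together with the claim, this shows that every point of $\partial\Omega_0$ is within a bounded distance of a ball of radius $\frac12$ contained in $\Omega_0$. The bound is independent of $\Lambda$. So \eqref{eq:EH} gives $|A|\le C'$ on the limit at time zero, with $C'$ independent of $\Lambda$. The same is true of the Grim hyperplane.

By contradiction, for each $R$ and small $\e$ we have $|A|\le CC'\varrho^{-2}$ where $\sd\le R\varrho^2$. For $R=R(\Lambda)$ large, Lemma \ref{lem:thickness} and the bound outside $B_{7\e}$ give $|A|\le\varrho^{-2}$ elsewhere. It suffices to take $\Lambda>CC'+1$.
\end{proof}

\section{Collapsing singularity models}\label{sec:models}

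We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $n\ge9k+1$. Let $P\subset\R^k$ be a symmetric cone with normals $N_0$, as in \S\ref{ssec:cones}, and let $\delta>0$. There is a closed, connected, immersed hypersurface of $\R^{n+1}$ with $H>0$ whose mean curvature flow $\{\M_t\}_{t\in[0,T)}$ has the following properties.
\begin{enumerate}
\item The curvature is bounded outside every neighbourhood of the origin, and $(T-t)^{2/3}\max_{\M_t}H$ is bounded above and below by positive constants. The tangent flow at $(0,T)$ is a hyperplane of multiplicity two.
\item Some limit flow at $(0,T)$ is the translating solution generated by $\Sigma\times\R^{n-k}$. Here $\Sigma\subset\R^{k+1}$ is a convex, locally uniformly convex, $\Gamma$-invariant translator which sweeps out $(-\frac\pi2,\frac\pi2)\times\R^k$. Its squash-down is
\[
\bigcap_{w\in N}\{p\in\R^k:\inner pw\le1\}\,,
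\]
where $N\subset S^{k-1}$ is within Hausdorff distance $\delta$ of $N_0$.
\item Every limit flow obtained by normalizing $H$ at points of maximal mean curvature, at times tending to $T$, is a convex eternal solution in a slab and is not a Grim hyperplane. In particular, this applies to Hamilton's Type II rescaling.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $\delta$ is small. Fix the constants as in Proposition \ref{prop:apriori}, with $\lambda$ also small compared with $\delta^2$. By that proposition, each solution in our family remains controlled until either equality occurs in (C4) or $\tau$ tends to zero. Indeed, while $\tau$ is bounded below, so is $r$, and the curvature is then bounded.

\begin{claim}
For some $\mathbf s\in[-\frac13,\frac13]^2$, equality never occurs in {\rm(C4)}.
\end{claim}
\begin{proof}
Let $O_i^\pm$ be the set of $\mathbf s$ for which $\pm s_i(t)>\frac14$ at some time $t$ up to which the solution is controlled with strict inequalities. By continuous dependence on initial data, $O_i^\pm$ is relatively open. It contains the side $\{s_i=\pm\frac13\}$ of the square.

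By Lemmas \ref{lem:sheets} and \ref{lem:planar}(1), after any time $t$ the quantity $\frac13r^3-\tau$ changes by at most $o(1)\tau(t)$, and $\sigma$ changes by at most $Cr(t)^3$. So once $|s_i|>\frac14$, the sign of $s_i$ can no longer change. Hence $O_i^+\cap O_i^-=\emptyset$.

By the Poincar\'e--Miranda theorem, the two functions
\[
\dist\big(\mathbf s,(O_i^+)^c\big)-\dist\big(\mathbf s,(O_i^-)^c\big)\,,\qquad i=1,2\,,
\]
have a common zero, where complements are taken in the square. This zero lies in none of the four sets, so it has the required property.
\end{proof}

Fix such an $\mathbf s$. The solution is controlled on every compact subinterval of $[0,T)$, where $\tau\to0$ as $t\to T$. By Lemma \ref{lem:sheets} and (C4), $r^3\asymp\tau\asymp T-t$. The curvature bounds in (1) follow from (C2), the bound outside $B_{7\e}$, and \eqref{eq:Hlower}. By Lemma \ref{lem:thickness}, $D^2u$ is bounded on $B_{r(t)/2}$. Since $u(0,t)=O(T-t)$, $Du(0,t)=0$ and $r(t)\gg\sqrt{T-t}$, the tangent flow is $\{x=0\}$ with multiplicity two. This proves (1).

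The points of the edge on the positive $y_1$-axis are isolated fixed points of $\Gamma\times O(n-k)$. They stay on the axis and never collide. Let $p$ be the one nearest the origin. Its normal is $e_1$, and we write its position as $\rho(t)e_1$. Since $\psi(e_1)=\frac13\cos\Theta$, Lemma \ref{lem:models} with $t_\ast=t$ gives, for $t$ near $T$,
\begin{equation}\label{eq:vertex}
r(t)^3\le\rho(t)^3\le\frac{r(t)^3}{\cos\Theta-3\lambda^2}\,.
\end{equation}

Take an edge limit at $p$ along any times $t_i\to T$, with $t_\ast=(t_i+T)/2$. It is eternal, because $T-t_i\gg\rho(t_i)^4$. By Lemmas \ref{lem:edge} and \ref{lem:thickness}, it sweeps out the slab of width $\pi$. As in \S\ref{sec:transverse}, (C3) forces it to split off $\R^{n-k}$.

At points within $2\lambda$ of $e_1$, the direction of $D\psi$ is within $C\lambda$ of $N_0$. So Lemma \ref{lem:squash} shows that each $w\in N$ is within $\delta$ of $N_0$. We may take $N$ to be the set of normals at regular points of $\partial\Omega_\ast$, which is $\Gamma$-invariant. Since $N_0$ is a single orbit, the Hausdorff distance between $N$ and $N_0$ is at most $\delta$. In particular $N$ spans $\R^k$, so the factor of the limit in $\R^{k+1}$ contains no line. By the strong maximum principle for $A$, this factor is locally uniformly convex.

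Now choose $t_i$ so that the bounded function $\rho(t)^2H(p,t)$ tends to its upper limit along $t_i$. On the corresponding edge limit, $H(p,\cdot)$ has a maximum at time zero, so $\partial_tH(p,0)=0$. Also $\nabla H(p,0)=0$ by symmetry. By \S\ref{ssec:convex}, the limit is a translator. This proves (2).

For any edge limit at $p$, the squash-down contains $e_1/(\cos\Theta+\delta)$. So $H(p,0)\ge1/(\cos\Theta+\delta)$ by \eqref{eq:harnack}. Combining this with \eqref{eq:vertex},
\[
\liminf_{t\to T}\ \alpha\,r(t)^2\max_{\M_t}H\ge\frac{(\cos\Theta-3\lambda^2)^{2/3}}{\cos\Theta+\delta}>1\,,
\]
provided that $\delta$ and $\lambda$ are small. By (C2) and Lemma \ref{lem:thickness}, points of maximal mean curvature have $\varrho\le C_\Lambda r$ and $\sd\le C_\Lambda\varrho^2$. So the limit flows in (3) are, up to similarity, eternal edge limits. These are convex and sweep out the slab of width $\pi$.

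By Corollary \ref{cor:project}, $q\ge\alpha r^2$ on the edge. Hence each of these edge limits has $H>1$ somewhere. The Grim hyperplane of width $\pi$ has $H\le1$ everywhere, so (3) follows.
\end{proof}

Recall that for each $w>\pi$ there is, up to isometry, exactly one complete, locally uniformly convex translating graph of unit speed in $\R^3$ which sweeps out a slab of width $w$ \cite{HIMW}; see also \cite{BLT2,SX}. This is the flying wing of width $w$.

\begin{corollary}\label{cor:wings}
Let $n\ge19$. For a dense set of widths $w\in(\pi,\infty)$, the product of $\R^{n-2}$ with the flying wing of width $w$ is a limit flow of a closed, immersed, mean convex mean curvature flow in $\R^{n+1}$.
\end{corollary}
\begin{proof}
Take $k=2$ and $\Gamma=\{\pm1\}$. By symmetry, the translator $\Sigma$ moves in the direction $-e_1$. Its speed is the distance from the origin to the vertex of its squash-down, which tends to $\sec\Theta$ as $\delta\to0$. After rescaling to unit speed, $\Sigma$ is therefore a flying wing whose width is as close to $\pi\sec\Theta$ as we please. Since $\Theta\in(0,\frac\pi2)$ is arbitrary, the corollary follows.
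\end{proof}

\end{document}
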